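\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Z}{\mathbf Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\ol}{\overline}

\begin{document}

\title{Finitely generated torsion-free amenable simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct continuum many finitely generated infinite simple groups that are amenable and torsion-free. This answers a question of Grigorchuk, Kravchenko and Olshanskii. The groups can be chosen to contain any given finitely generated amenable subgroup of a torsion-free virtually prosolvable profinite group. We also embed every countable torsion-free amenable group in a finitely generated torsion-free amenable weakly mixing group.
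\end{abstract}

\section{Introduction}

A group is \emph{weakly mixing}, or \emph{WM}, if all its finite-dimensional unitary representations are trivial. For a countable group this means that its ergodic probability-preserving actions are automatically weakly mixing. For a finitely generated group it means that every finite quotient is trivial \cite[Proposition 2.2]{GKO}. In particular, finitely generated infinite simple groups are WM.

Answering a question of Bergelson, Grigorchuk, Kravchenko and Olshanskii \cite{GKO} constructed infinite torsion-free amenable WM groups. They proved that every countable torsion-free amenable group embeds in a countable simple group with the same two properties. Their simple groups are ascending unions and are not finitely generated. They asked for finitely generated WM examples, and posed the following stronger problem \cite[Question 1.2]{GKO}.

\begin{question}\label{q1}
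Can a finitely generated infinite simple group be both amenable and torsion-free?
\end{question}

The first finitely generated infinite simple amenable groups were found by Juschenko and Monod \cite{JM}, building on work of Matui \cite{Ma}. Nekrashevych \cite{Ne} obtained periodic examples of intermediate growth, and Zhang \cite{Zh} periodic examples of exponential growth. Kionke and Schesler \cite{KS} embedded every finitely generated residually finite amenable group in a finitely generated simple amenable group. A finitely presented example appears in the recent preprint \cite{OA}. All these groups have torsion, as do all other examples we know of.

We answer Question \ref{q1} in the affirmative, with an embedding theorem (Theorem \ref{thm:simple}). If WM is required instead of simplicity, the embedding works for all countable torsion-free amenable groups (Theorem \ref{thm:WM}). We do not know whether all of these embed in simple examples.

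Our groups are limits of torsion-free amenable groups in a space of marked groups. A F\o lner set is preserved by finitely many relations, and so is the fact that a given element is a normal generator. The task is therefore to perturb an approximating group so that a prescribed element normally generates its commutator subgroup. Each approximating group lies in a permutational wreath product with base $\Z[\Omega]$. We drop all but finitely many of the commutation relations in the base, and let the resulting group act on a finite set as an alternating or symmetric group. This creates torsion. We remove it by passing to an extension with solvable kernel, which cannot create new perfect quotients.

Several ideas come from earlier work. Olshanskii, Osin and Sapir \cite{OOS} obtained amenable groups as limits of non-amenable ones by imposing relations at widely separated scales. Producing alternating quotients from long cycles and a theorem of Jordan is a familiar method; see Wilton \cite{Wi}. The prototype for removing torsion is Higman's theorem \cite{Hi} that $F/N'$ is torsion-free, for $F$ free and $N$ normal in $F$; this is also the basis of the second construction in \cite{GKO}. Linnell and Schick \cite{LS} and Schreve \cite{Sc} factor maps to finite groups through torsion-free elementary amenable groups in much greater generality. We need in addition that the kernel of the factorization be solvable, and Section \ref{sec:torsion} proves a statement of this kind. It uses towers of the type introduced by Agol \cite{Ag}, a variant of the retractions of Haglund and Wise \cite{HW}, and a filtration of functions by degree analogous to that of Varchenko and Gelfand \cite{VG}.

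\section{Preliminaries}

Groups act on the left, $[x,y]=xyx^{-1}y^{-1}$, and $G'$ is the commutator subgroup of $G$. Statements from \cite{GKO} are numbered as in the arXiv version.

\begin{defn}
A group is \emph{admissible} if it is finitely generated, amenable, and embeds in a torsion-free profinite group that has an open prosolvable subgroup.
\end{defn}

We always fix such an embedding and denote closures by a bar. The profinite completion of a poly-$\Z$ group is torsion-free and solvable. Hence every finitely generated amenable group that is residually poly-$\Z$ is admissible. Examples are the finitely generated torsion-free nilpotent groups, the free solvable groups of finite rank, $\Z\wr\Z$, and the Basilica group (see \cite[Remark 3.8]{GKO}).

A finitely generated torsion-free virtually abelian group $G$ is also admissible. Indeed, let $T$ be an abelian normal subgroup of finite index, let $g\in G$, and let $n$ be a multiple of $[G:T]$. Then $(\tau g)^n=1$ is a system of linear equations over $\Z$ in the unknown $\tau$. If it has a solution in the profinite completion $\widehat T$, it has one in $T$, which forces $g\in T$. So $\widehat G$ is torsion-free.

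\begin{lem}\label{lem:wreath}
Let $C$ be a finitely generated group. Let $T$ be a finitely generated perfect group acting transitively on a set $I$ with $|I|\ge3$. Let $M$ be the kernel of the map $C^{(I)}\to C/C'$ that multiplies the coordinates. Then $M\rtimes T$ is finitely generated and is the normal closure of $T$. If $|I|$ exceeds a number depending only on $C$, then $C$ embeds in $M$.
\end{lem}

\begin{proof}
Let $d_{xy}(c)$ have the value $c$ at $x$, the value $c^{-1}$ at $y$, and $1$ elsewhere, with $d_{xx}(c)=1$. Then $d_{xy}(c)d_{yz}(c)=d_{xz}(c)$. Let $c$ run over a finite generating set of $C$. For distinct $x,y,z$, commutators between the subgroups $\langle d_{xy}(c)\rangle_c$ and $\langle d_{xz}(c)\rangle_c$ give the copy of $C'$ at $x$. It follows that the $d_{xy}(c)$ generate $M$. Fix $x$. Then $M\rtimes T$ is generated by $T$ and the $d_{x,sx}(c)$, where $s$ runs over generators of $T$. Modulo the normal closure of $T$, the map $g\mapsto d_{x,gx}(c)$ is a homomorphism from $T$ to an abelian group, and is therefore trivial.

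Choose $c_1,\dots,c_r\in C$ giving a basis of $C/C'$ modulo torsion, and let $\chi_i:C\to\Z$ be the dual homomorphisms. Under the embedding
$c\mapsto(c,c_1^{-\chi_1(c)},\dots,c_r^{-\chi_r(c)})$,
the product of the coordinates lies in the finite torsion subgroup of $C/C'$. Repeating this embedding a suitable number of times gives an embedding in $M$.
\end{proof}

\begin{lem}\label{lem:B0}
Every admissible group $C$ embeds in an infinite perfect admissible group $B_0$ that is the normal closure of one element.
\end{lem}

\begin{proof}
Take $n\ge5$ large and write $\Alt(n)=F/N$ with $F$ free of rank $2$. The group $T=F'/N'$ is torsion-free and perfect \cite[Lemma 4.1 and Theorem 4.2]{GKO}. It is finitely generated and virtually abelian, and it maps onto $\Alt(n)$ with abelian kernel. Being perfect, it is the normal closure of any element outside this kernel. Apply Lemma \ref{lem:wreath} to the action of $T$ on $n$ points, and put $B_0=M\rtimes T\le \ol C^{\,n}\rtimes\widehat T$.
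\end{proof}

Let $Y$ be a finite set. We regard $P\wr\Sym(Y)$ as the group of permutations of $Y\times P$ of the form
\[
g(y,p)=(gy,\;c(g,y)p),
\]
and call $c(g,y)\in P$ the \emph{label} of $g$ at $y$. We identify $\Sym(Y)$ with the elements all of whose labels are trivial. An element is \emph{supported in} $Y_0\subset Y$ if it is the identity outside $Y_0\times P$.

We use the following theorem of Jordan \cite[Section 3.3]{DM}. \emph{For each $\mu$ there is $n_0$ such that, if $|Y|\ge n_0$, a primitive subgroup of $\Sym(Y)$ with a non-trivial element moving at most $\mu$ points contains $\Alt(Y)$.}

For a finitely generated group $G$, let $G^\dagger$ be the intersection of the kernels of all homomorphisms $G\to\Z$. Given an integer $\ell\ge1$, put
\[
G^{[0]}=G,\qquad G^{[1]}=G^\dagger G^\ell,\qquad G^{[m+1]}=(G^{[m]})^{[1]}.
\]
These are characteristic subgroups of finite index. Every homomorphism $G_1\to G_2$ maps $G_1^{[m]}$ into $G_2^{[m]}$.

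\begin{lem}\label{lem:tower}
The group $G/(G^{[m]})^\dagger$ is solvable and virtually abelian, and its profinite completion is torsion-free.
\end{lem}

\begin{proof}
The first two claims are clear. Suppose that an element $g$ of finite order lies in the completion of $G^{[i]}/(G^{[m]})^\dagger$. It maps trivially to the completion of the free abelian group $G^{[i]}/(G^{[i]})^\dagger$. If $i<m$, it follows that $g$ lies in the completion of $G^{[i+1]}/(G^{[m]})^\dagger$. If $i=m$, it follows that $g=1$.
\end{proof}

\section{The construction of torsion-free simple groups}

\begin{thm}\label{thm:simple}
Every admissible group embeds in a finitely generated, infinite, torsion-free, amenable, simple group. There are $2^{\aleph_0}$ pairwise non-isomorphic choices for the latter.
\end{thm}

\begin{cor}
There are $2^{\aleph_0}$ pairwise non-isomorphic finitely generated, torsion-free, amenable, simple WM groups.
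\end{cor}

\begin{thm}\label{thm:WM}
Every countable torsion-free amenable group embeds in a finitely generated, torsion-free, amenable WM group.
\end{thm}

We first describe the approximating groups. Fix $B_0$ as in Lemma \ref{lem:B0}, with a finite generating set $S$, and put
\[
\Theta=\langle B_0,\,a\mid [a,sas^{-1}]=1\ (s\in S)\rangle .
\]
For $s\in S$ the element $d=[a,s]$ commutes with $a$, so $a^nsa^{-n}=d^ns$ for all $n\in\Z$. Thus $\langle B_0,aB_0a^{-1}\rangle$ is the normal closure of $B_0$. Since $B_0$ is perfect, we get
\begin{equation}\label{eq:theta}
\Theta'=\langle B_0,\;aB_0a^{-1}\rangle .
\end{equation}
In particular, $\Theta'$ is finitely generated and perfect.

\begin{defn}\label{def:stage}
Let $P=\langle B_0,t,u\rangle$ be an admissible group containing $B_0$. Put $B=\langle B_0,t\rangle$, and let $H$ be a subgroup of $B$ with $H=B\cap\ol H$. Let $\Omega=B/H$, with base point $\omega=H$, and let $\Z[\Omega]$ be the free abelian group with basis $(\delta_\nu)_{\nu\in\Omega}$. We call $(P,H,t,u)$ a \emph{stage} if the following hold.
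\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} $H$ contains $t$ and is centralized by $u$. The normal closure of $u$ in $P$ contains $B_0$.
\item\label{S2} The identity of $B_0$ and $a\mapsto\delta_\omega t$ define a homomorphism $\pi:\Theta\to\Z[\Omega]\rtimes B$, and $\pi(\Theta)$ meets $\Z[\Omega]$ non-trivially.
\item\label{S3} No non-trivial element of $\ol H$ centralizes $B'$.
\item\label{S4} For every finite $F\subset P$, the set $\ol HF\ol HF\ol H$ has Haar measure zero in each left coset of $\ol{B'}$ in $\ol P$.
\end{enumerate}
\end{defn}

For every stage, $\pi(\Theta)$ is torsion-free and amenable, and $\pi$ is injective on $B_0$. The group $B'$ is the image of $\Theta'$, so it is perfect and is the normal closure of $B_0$ in $B$. One stage is $(B_0,\{1\},1,u)$, where $u$ normally generates $B_0$.

The main work is in the next proposition, which is proved in Section \ref{sec:key}.

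\begin{prop}\label{prop:key}
Let $\pi$ be the homomorphism of a stage and let $\cF\subset\Theta$ be finite. There is a stage whose homomorphism $\pi_+$ has the following properties for all $w\in\cF$.
\begin{enumerate}[label=(\alph*)]
\item $\pi_+(w)=1$ if and only if $\pi(w)=1$.
\item If $w\in\Theta'$ and $\pi(w)\ne1$, then the normal closure of $\pi_+(w)$ in $\pi_+(\Theta')$ is all of $\pi_+(\Theta')$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:simple}]
Choose $B_0$ to contain the given group. Start with any stage $\pi_0$ and any finite set $\cF_0\subset\Theta$. Given $\pi_n$ and $\cF_n$, let $\pi_{n+1}$ be given by Proposition \ref{prop:key}. Then choose a finite set $\cF_{n+1}\supset\cF_n$ containing the following elements.
\begin{enumerate}[label=(\roman*)]
\item The $n$-th element in a fixed enumeration of $\Theta$.
\item All $x^{-1}y$ and $x^{-1}sy$ with $x,y\in D_n$ and $s\in S\cup\{a\}$. Here $D_n\subset\Theta$ is a set that $\pi_{n+1}$ maps bijectively onto a $2^{-n}$-F\o lner set of $\pi_{n+1}(\Theta)$ for these generators.
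\item For each $w\in\cF_n\cap\Theta'$ with $\pi_n(w)\ne1$, and each $s$ in a fixed finite generating set of $\Theta'$, an element $s^{-1}z\in\ker\pi_{n+1}$, where $z$ is a product of $\Theta'$-conjugates of $w^{\pm1}$.
\end{enumerate}
For $w\in\cF_n$, whether $\pi_j(w)=1$ does not depend on $j\ge n$. Let $R$ be the normal subgroup of those $w$ with $\pi_j(w)=1$ for all large $j$.

The group $\Theta/R$ is torsion-free and contains $B_0$, because this is true of every $\pi_j(\Theta)$. It is amenable by (ii). Its subgroup $G=\Theta'/(\Theta'\cap R)$ contains $B_0$, is finitely generated by \eqref{eq:theta}, and is simple by (iii).

The infinite group $\pi_n(\Theta')$ maps onto the residually finite group $B'\neq 1$ of its stage, so it is not simple. Hence some $w\in\Theta'$ lies in exactly one of $\ker\pi_n$ and $R$. Had we added $w$ to $\cF_n$, we would have obtained a limit that disagrees with $R$ on $w$. So every finite initial part of the construction has two finite continuations that disagree permanently on an element of $\Theta'$. Repeated branching gives $2^{\aleph_0}$ different subgroups $\Theta'\cap R$. There are only countably many homomorphisms from $\Theta'$ to a given countable group, so we obtain $2^{\aleph_0}$ isomorphism types.
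\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:WM}]
Let $C$ be countable, torsion-free and amenable. By \cite[Lemma 3.6]{GKO}, $C\le C_1'$ for some group $C_1=\{h_0,h_1,\dots\}$ with the same properties. We apply the construction of B.~H.~Neumann and H.~Neumann \cite{NN}. Let $f:\Z\to C_1$ take the value $h_i$ at $2^i$ and $1$ elsewhere, and let $D\le C_1^{\Z}\rtimes\Z$ be generated by $f$ and the shift. The supports of two different shifts of $f$ share at most one point. Therefore $D$ is an extension of a subgroup of $C_1^{(\Z)}$ by a metabelian group, and $D$ contains each $[h_i,h_j]$, placed at $0$. So $D$ is a finitely generated torsion-free amenable group containing $C$.

Apply Lemma \ref{lem:wreath} to $D$ and to a group $G$ from Theorem \ref{thm:simple}, acting on itself. The group $M\rtimes G$ is finitely generated, torsion-free and amenable, and it contains $D$. It is the normal closure of the infinite simple group $G$, so it has no non-trivial finite quotient.
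\end{proof}

\section{Torsion in quotients of virtual Artin groups}\label{sec:torsion}

The notation of this section is independent of the previous one. Let $\Delta$ be a finite simplicial graph and $A(\Delta)$ its right-angled Artin group, with generators $v_\nu$, $\nu\in\Delta$. Let $A_\nu$ be the subgroup generated by the $v_\mu$ with $\mu$ in the link $\lk\nu$. Let a finite group $Q$ act on $\Delta$, and put $\Gamma=A(\Delta)\rtimes Q$.

The universal cover $X$ of the Salvetti complex is a CAT(0) cube complex with vertex set $X^0=A(\Delta)=\Gamma/Q$. The group $\Gamma$ acts on it, preserving the orientations of edges. Let $W_\nu$ be the hyperplane dual to the edge from $1$ to $v_\nu$. We use the following standard facts (see \cite{HW}).

Every hyperplane is a translate of some $W_\nu$. The stabilizer of $W_\nu$ in $\Gamma$ is $A_\nu\rtimes Q_\nu$, where $Q_\nu$ is the stabilizer of $\nu$. The hyperplanes crossing $W_\nu$ are the $\lambda W_\mu$ with $\lambda\in A_\nu$ and $\mu\in\lk\nu$. They correspond bijectively to the hyperplanes of the convex subcomplex $X_\nu$ with vertex set $A_\nu$, and two of them cross in $X$ if and only if they cross in $X_\nu$. The intersection of pairwise crossing hyperplanes is non-empty and connected.

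Let $K$ be a normal subgroup of finite index in $\Gamma$. Consider the following conditions, for all $\nu\in\Delta$.
\begin{enumerate}[label=(K\arabic*)]
\item\label{K1} The image of $A_\nu$ in $\Gamma/K$ is solvable.
\item\label{K2} Let $\mu,\mu'\in\lk\nu$ and $g\in KA_\nu$. If $gW_{\mu'}=W_\mu$, then $\mu'=\mu$. If $gW_{\mu'}$ crosses $W_\mu$, then $\mu'$ is adjacent to $\mu$.
\end{enumerate}
Both hold when $Q=1$ and $K=A(\Delta)$. Condition \ref{K2} implies that no hyperplane crosses a $K$-translate of itself.

\begin{prop}\label{prop:torsion}
Assume \ref{K1} and \ref{K2}, and let $\ell=[\Gamma:K]^2$. There is $m$ such that every element of prime order in $\Gamma/K^{[m]}$ is conjugate, modulo $K$, to an element of $Q$.
\end{prop}

In the next two lemmas $\ell$ is arbitrary.

\begin{lem}\label{lem:retract}
Assume \ref{K2}. Let $(U_1,\dots,U_d)$ and $(U'_1,\dots,U'_d)$ be tuples of pairwise crossing hyperplanes, with $U_i'\in K^{[m]}U_i$ for each $i$. Then the first tuple is carried to the second by an element of the subgroup generated by $K^{[m]}$ and the conjugates of the groups $A_\nu^{[m]}$.
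\end{lem}

\begin{proof}
We use induction on $d$, for all $\Delta$, $Q$ and $K$ at once. The case $d=1$ is trivial. After translating both tuples, and then moving the second by an element of $K^{[m]}$, we may assume $U_1=U_1'=W_\nu$.

For $\mu\in\lk\nu$, give the colour $\mu$ to the hyperplanes in $KA_\nu W_\mu$ and to the edges dual to them. The colouring is $K$-invariant. By \ref{K2}, a hyperplane has at most one colour, and crossing coloured hyperplanes have adjacent colours.

For $x\in X^0$, follow an edge path from $1$ to $x$. Read $v_\mu^{\pm1}$, according to orientation, on each edge of colour $\mu$, and read nothing on uncoloured edges. The boundary of a square reads $1$, so this defines a map $r:X^0\to A_\nu$. It is the identity on $A_\nu$. It satisfies $r(gx)=\rho(g)r(x)$ for $g\in K$, where $\rho(g)=r(g\cdot1)$ defines a homomorphism $K\to A_\nu$. Opposite coloured edges of a square are mapped to equal edges or to opposite edges of a square. Hence $r$ induces a $\rho$-equivariant map from the coloured hyperplanes to the hyperplanes of $X_\nu$, which is the identity on the latter.

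For $i\ge2$, both $U_i$ and $U_i'$ are hyperplanes of $X_\nu$. If $U_i'=gU_i$ with $g\in K^{[m]}$, then applying $r$ gives $U_i'=\rho(g)U_i$, and $\rho(g)\in A_\nu^{[m]}$. Apply the induction hypothesis to the Artin group $A_\nu$, with $A_\nu$ in the role of $K$. It gives a single element of $A_\nu^{[m]}$ carrying $U_i$ to $U_i'$ for all $i\ge2$. This element preserves $W_\nu$.
\end{proof}

\begin{lem}\label{lem:degree}
Assume \ref{K2}, and suppose that $A_\nu^{[c]}\le K$ for all $\nu$. Let $p$ be a prime with $p^2\mid\ell$, let $j\ge0$, and put $m=j+(c+1)\dim X$. Let $g\in\Gamma$ satisfy $g^p\in K^{[m]}$. Let $f:X^0\to\Z/p$ be such that $f(\gamma x)-f(x)$ is independent of $x$, both for $\gamma=g$ and for each $\gamma\in K^{[j]}$. Then $f(gx)=f(x)$.
\end{lem}

\begin{proof}
Identify the vertices of a $d$-cube $\sigma$ with $\{0,1\}^d$ using the orientation of the edges, and put
\[
\partial f(\sigma)=\sum_{x\in\{0,1\}^d}(-1)^{d-(x_1+\dots+x_d)}f(x).
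\]
Say that $f$ has \emph{degree at most $d$} if $\partial f$ vanishes on all $(d+1)$-cubes. Every function has degree at most $\dim X$, and a function of degree at most $0$ is constant. If $f$ has degree at most $d$, then on $d$-cubes $\partial f$ depends only on the $d$ hyperplanes through the cube, because their intersection is connected.

Suppose that $f$ has degree at most $d$, where $d\geq1$. Suppose also that $g$ and the elements of $K^{[i]}$ change $f$ only by constants, where $i+c+1\le m$. We shall lower the degree by subtracting a function invariant under $g$ and $K^{[i+c+1]}$. This does not change $f(gx)-f(x)$. After at most $\dim X$ such steps the function is constant, which proves the lemma.

Put $N=K^{[i+c]}$. For an $N$-orbit $\cW$ of hyperplanes, let $\kappa_\cW:X^0\to\Z$ increase by $1$ along each oriented edge dual to a member of $\cW$, and be constant along all other edges. It is determined up to an additive constant. The map $n\mapsto\kappa_\cW(nx)-\kappa_\cW(x)$ is a homomorphism $N\to\Z$ that does not depend on $x$. So $\kappa_\cW$ is invariant modulo $\ell$ under $N^{[1]}$, and in particular under $g^p$.

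We can choose the constants so that
\begin{equation}\label{eq:kappa}
\kappa_{g\cW}(gx)\equiv\kappa_\cW(x)\pmod p\qquad\text{for all }\cW\text{ and }x.
\end{equation}
If $g\cW\neq\cW$, choose the constant for $\cW$ and transport it by $g,\dots,g^{p-1}$. If $g\cW=\cW$, then $\kappa_\cW(gx)-\kappa_\cW(x)$ is a constant $e$ with $pe\equiv0\pmod{\ell}$, and so $p\mid e$.

The $d$ hyperplanes through a $d$-cube $\sigma$ lie in $d$ distinct $N$-orbits. Let $O(\sigma)$ be the set of these orbits. Since $A_\nu^{[c+i]}\le K^{[i]}$, Lemma \ref{lem:retract} shows that if $O(\sigma)=O(\sigma')$, then an element of $K^{[i]}$ carries the hyperplanes through $\sigma$ to those through $\sigma'$. On $d$-cubes, $\partial f$ is invariant under $K^{[i]}$ and $g$. Therefore $\partial f(\sigma)=\alpha(O(\sigma))$, where $\alpha$ is a $g$-invariant function on the $d$-element sets of $N$-orbits. We take $\alpha$ to be zero on sets that do not occur. The finite sum
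\[
f_1=\sum_O\alpha(O)\prod_{\cW\in O}\kappa_\cW\pmod p
\]
is invariant under $N^{[1]}$, and under $g$ by \eqref{eq:kappa}. On a $d$-cube $\sigma$, the functions $\kappa_\cW$ with $\cW\in O(\sigma)$ are the $d$ coordinates, up to constants, and all other $\kappa_\cW$ are constant. Hence $\partial f_1(\sigma)=\alpha(O(\sigma))$, and $f-f_1$ has degree at most $d-1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:torsion}]
We first show that $A_\nu^{[c]}\le K$ for some $c$. By \ref{K1}, the image of $A_\nu$ in $\Gamma/K$ has a subnormal series whose factors have prime orders $p$ with $p^2\mid\ell$. It is thus enough to show that every homomorphism $\chi:A_\nu^{[j]}\to\Z/p$ vanishes on $A_\nu^{[j']}$ for large $j'$. Choose $f:A_\nu\to\Z/p$ with $f(\gamma x)=f(x)+\chi(\gamma)$ for $\gamma\in A_\nu^{[j]}$. Apply Lemma \ref{lem:degree} to the Artin group $A_\nu$, with $A_\nu$ in the role of $K$ and with $c=0$. It gives $\chi(g)=0$ for all $g\in A_\nu^{[j+\dim X_\nu]}$.

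Now fix a $c$ that works for all $\nu$, and let $m=(c+1)\dim X$. Suppose that $g\in\Gamma$ has prime order $p$ modulo $K^{[m]}$. We may assume $g\notin K$, so that $p^2\mid\ell$. If $g$ had no fixed point in $K\backslash X^0$, there would be a $K$-invariant function $f:X^0\to\Z/p$ with $f(gx)=f(x)+1$. This contradicts Lemma \ref{lem:degree} with $j=0$. So $g$ fixes a point of $K\backslash\Gamma/Q$, which means that a conjugate of $g$ lies in $KQ$.
\end{proof}

\section{The passage from one stage to the next}\label{sec:key}

We now prove Proposition \ref{prop:key}. Fix a stage $(P,H,t,u)$ and a finite set $\cF\subset\Theta$. By \ref{S2}, after conjugating, we can find $f\in\Theta$ such that $\pi(f)$ lies in $\Z[\Omega]$ and has a non-zero coefficient at $\omega$. We add $f$ to $\cF$.

Note that $B$ acts faithfully on $\Omega$. Indeed, the kernel lies in $H$ and is centralized by all $B$-conjugates of $u$. These generate the normal closure of $u$ in $P$, which contains $B'$ by \ref{S1}. So the kernel is trivial by \ref{S3}.

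\subsection*{A partially commutative cover}

Let $F$ be a finite symmetric subset of $B\smallsetminus H$. Join $xH$ to $x'H$ in $\Omega$ when $x^{-1}x'\in HFH$, and put
\[
\Gamma=A(\Omega)\rtimes B=\langle B,\,v\mid [v,h]=1\ (h\in H),\ [v,bvb^{-1}]=1\ (b\in F)\rangle .
\]
Here $v=v_\omega$ and $v_{xH}=xvx^{-1}$.

Substituting $a=vt$ in a word in $B_0$ and $a$ gives a word in the $v_\nu$ followed by an element of $B$. Do this for the relators $[a,sas^{-1}]$, and for words representing the elements of $\cF$. Choose $F$ so large that $\omega$ and all the vertices $\nu$ that occur lie in one finite clique $J$. Then $a\mapsto vt$ defines a homomorphism $\Theta\to\Gamma$. It sends each $w\in\cF$ to
\begin{equation}\label{eq:normalform}
\Big(\prod_{\nu\in J}v_\nu^{e_\nu}\Big)\,b,\qquad\text{where}\quad\pi(w)=\Big(\sum_{\nu\in J}e_\nu\delta_\nu\Big)\,b .
\end{equation}
We apply homomorphisms defined on $\Gamma$ to $\Theta$ through this map.

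\subsection*{An action on a finite set}

Put $F_1=F\cup\{1\}$. Choose an open normal prosolvable subgroup $L$ of $\ol P$ so small that:
\begin{itemize}[noitemsep]
\item $F\cap HL=\emptyset$;
\item each non-trivial $b$ occurring in \eqref{eq:normalform} acts non-trivially on $B/H(B\cap L)$;
\item the image of $HF_1HF_1H$ contains less than a tenth of $B/(B\cap L)$.
\end{itemize}
The first two are possible because $H$ is closed in $B$ and $B$ is faithful on $\Omega$. The third is possible because, by \ref{S4}, $\ol HF_1\ol HF_1\ol H$ is a closed null subset of $\ol B$.

Let $Q$ be the permutation group induced by $B$ on $B/H(B\cap L)$. Let $H_Q$ and $U$ be the images in $Q$ of $H$ and $HF_1H$. Then $H_Q$ contains no non-trivial normal subgroup of $Q$, and $|U^{-1}U|<|Q|/10$. The symmetric set $Z=Q\smallsetminus U^{-1}U$ therefore generates $Q$. List its elements as $z_1,\dots,z_r$, and put $z_0=z_1$.

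Let $k$ be a large prime. In particular, $k$ exceeds $|Q|$, $2r+2$, and all $|e_\nu|$ in \eqref{eq:normalform}. Let $Y$ be the quotient of $Q\times\Z/k$ by the identifications
\begin{equation}\label{eq:glue}
(x,2s+1)=(xz_s,2s)\qquad(x\in Q,\ 0\le s\le r).
\end{equation}
We still write $(x,i)$ for points of $Y$. Call the indices $0,\dots,2r+1$ \emph{double} and the others \emph{single}. The group $Q$ acts freely on $Y$ by left multiplication. Since $z_s\notin U^{-1}U$, the set $U\times\Z/k$ injects into $Y$. Its image $\cS$ is $H$-invariant and satisfies
\begin{equation}\label{eq:sparse}
|\cS|\le|Y|/5,
\end{equation}
because $|Y|\ge k|Q|/2$.

Put $\gamma_0=u$ and $\gamma_i=1$ for $i\neq0$. Let $b\in B$ act on $Y\times P$ by $b(y,p)=(by,bp)$. Let $v$ act by
\[
\big((h,i),\gamma_ip\big)\longmapsto\big((h,i+1),\gamma_{i+1}p\big)\qquad(h\in H_Q,\ i\in\Z/k,\ p\in P),
\]
and trivially elsewhere. Then $v$ has order $k$, and it commutes with $H$ because $u$ does. We write $\supp v\subset Y$ for the set of points that it moves.

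The conjugate $xvx^{-1}$ is supported in $xH_Q\times\Z/k$. For $x\in HF_1H$ these sets lie in $\cS$, and they are disjoint for distinct cosets $xH_Q$. In particular, $v$ and $bvb^{-1}$ have disjoint supports when $b\in F$. So we have a homomorphism
\[
\varphi:\Gamma\to P\wr\Sym(Y),\qquad E:=\varphi(\Gamma).
\]
The elements $v_\nu$, $\nu\in J$, have pairwise disjoint supports inside $\cS$. We claim that
\begin{equation}\label{eq:visible}
\text{every $w\in\cF$ with $\pi(w)\ne1$ acts non-trivially on $Y$.}
\end{equation}
If $b\ne1$ in \eqref{eq:normalform}, then $w$ moves every $y$ with $by\notin\cS$. If $b=1$, then $0<|e_\nu|<k$ for some $\nu$, and $w$ moves the support of $v_\nu$.

\begin{lem}\label{lem:alt}
If $k$ is large, the permutation group $\Pi$ induced by $\Gamma$ on $Y$ contains $\Alt(Y)$.
\end{lem}

\begin{proof}
The group $\Pi=\langle Q,v\rangle$ is transitive. To prove that it is primitive, let $\approx$ be an invariant equivalence relation.

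Suppose first that $\supp v$ is not a union of classes. Then some class contains a fixed point of $v$ and a $k$-cycle of $v$, so all classes have at least $k$ elements. If $v$ moved a class, it would move at least $k^2$ points. But $|\supp v|=k|H_Q|<k^2$. So $v$ and its conjugates preserve every class, and $(x,i)\approx(x,i+1)$ for all $x$ and $i$. By \eqref{eq:glue}, and since $Z$ generates $Q$, there is only one class.

Suppose now that $\supp v$ is a union of classes. A point equivalent to $(1,i)$ then has the form $(h,j)$ with $h\in H_Q$. Applying powers of $v$ and then elements of $Q$, we get
\[
(x,i+n)\approx(xh,j+n)\qquad(x\in Q,\ n\in\Z/k).
\]
Assume $j\neq i$. Since $k$ is prime, there is $n$ with $i+n$ double and $j+n$ single. By \eqref{eq:glue}, $(z,i+n)\in\supp v$ for some $z\in Z$. But $(zh,j+n)\notin\supp v$, a contradiction. So $j=i$.

Consequently there is a subgroup $C\le H_Q$ such that the class of each point $(x,i)$ is $xC\times\{i\}$. By \eqref{eq:glue}, $Cz_s=z_sC$ for all $s$. So $C$ is normal in $Q$, and hence trivial. Thus $\Pi$ is primitive.

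The $Q$-conjugates of $v$ generate a normal subgroup of $\Pi$. It is not abelian, since otherwise it would be regular, whereas $v$ has fixed points. So two of these conjugates do not commute. Their supports meet only at points with a double index, and there are $(r+1)|Q|$ such points. Their commutator therefore moves at most $3(r+1)|Q|$ points. This bound does not depend on $k$, so Jordan's theorem applies.
\end{proof}

From now on $k$ is fixed so that Lemma \ref{lem:alt} holds.

\begin{lem}\label{lem:E}
\begin{enumerate}[label=(\alph*)]
\item $\varphi(\Theta)=E$.
\item $E'$ contains $(B')^Y\rtimes\Alt(Y)$.
\item If a subgroup $R\le E$ is normalized by $E'$ and acts non-trivially on $Y$, then $R\ge E'$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) On $Y$, the elements $v$ and $t$ commute and have coprime orders. So both are powers of $a=vt$ there, and $\Theta$ induces all of $\Pi$.

Let $\mathcal C\subset Y$ be a $k$-cycle of $v$, and let $y\in\mathcal C$. The element $\alpha=\varphi(f)$ is supported in the set of points of $Y$ that it moves, and this set lies in $\cS$. Over $\mathcal C$ it agrees with a generator of $\langle v\rangle$. By Lemma \ref{lem:alt} and \eqref{eq:sparse}, it has a conjugate $\beta$ in $\varphi(\Theta)$ whose support meets that of $\alpha$ exactly in $y$.

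Identify the fibres of $Y\times P$ over $\mathcal C$ with each other by powers of $v$. Identify the fibre over $\beta y$ with that over $y$ by $\beta$. Let $\tau$ be the transposition of the fibres over $y$ and $\alpha y$. It agrees with $\alpha$ on the support of $\beta$, so
\[
[\alpha,\beta]=\tau\cdot\beta\tau\beta^{-1}.
\]
This is a $3$-cycle of the fibres over $y$, $\alpha y$ and $\beta y$ that respects the identifications. Its conjugates by powers of $\alpha$ generate all even permutations of the fibres over $\mathcal C\cup\{\beta y\}$ that respect the identifications. Since $k$ is odd, $\varphi(\Theta)$ contains the restriction of $v$ to the fibres over $\mathcal C$. This holds for each cycle $\mathcal C$, so $\varphi(\Theta)$ contains $\varphi(v)$. It then contains $\varphi(t)$, and equals $E$.

(b) Take $\mathcal C=\{1\}\times\Z/k$. Let $\hat u\in P^Y$ have the value $u$ at $(1,0)$ and $1$ elsewhere. We have just shown that
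\begin{equation}\label{eq:twisted}
\hat u\Alt(\mathcal C)\hat u^{-1}\le E.
\end{equation}
In particular, $E$ contains $\Alt(\mathcal C\smallsetminus\{(1,0)\})$. Conjugating by $B$, we see that it contains $\Alt(Y_x)$ for every $x\in Q$, where $Y_x=\{(x,i):i\ne0\}$. The sets $Y_x$ cover $Y$, and $Y_x$ meets $Y_{xz_s}$ for $1\le s\le r$. Since $Z$ generates $Q$, it follows that $\Alt(Y)\le E$.

By \eqref{eq:twisted}, $E$ now contains $[\hat u,\sigma]$ for all $\sigma\in\Alt(\mathcal C)$. In the notation of Lemma \ref{lem:wreath}, it therefore contains $d_{yy'}(bub^{-1})$ for all $y,y'\in Y$ and $b\in B$. Let $M$ be the subgroup of $P$ generated by the elements $bub^{-1}$. Taking commutators as in that lemma, we get $(M')^Y\le E$. By \ref{S1}, $M$ contains the perfect group $B'$, and hence so does $M'$. Thus $E$ contains $(B')^Y\rtimes\Alt(Y)$, which is perfect and so lies in $E'$.

(c) The permutation group induced by $R$ on $Y$ is non-trivial and normalized by $\Alt(Y)$, so it contains $\Alt(Y)$. Choose a five-point set $Y_0\subset Y$ and $e\in R$ with $eY_0\cap Y_0=\emptyset$. For $\alpha,\beta\in\Alt(Y_0)$ we have $[\alpha^{-1},\beta]=[[e,\alpha],\beta]\in R$. Hence $R$ contains $\Alt(Y_0)$, and then $\Alt(Y)$.

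By (b) it follows that $R$ contains $d_{yy'}(b)$ for all $b\in B_0$. Since $B_0$ is perfect, $R$ contains $B_0^Y\rtimes\Alt(Y)$, and this group contains $\varphi(B_0)$. The same argument applies to $\varphi(a)^{-1}R\,\varphi(a)$, so $R$ also contains $\varphi(aB_0a^{-1})$. By (a) and \eqref{eq:theta}, $R\ge E'$.
\end{proof}

\subsection*{Removing the torsion}

There is an open normal subgroup $L_1\le L$ of $\ol P$ such that
\begin{equation}\label{eq:L1}
\text{every element of prime order in $\ol P/L_1$ lies in $L/L_1$.}
\end{equation}
Indeed, for each prime $p$ dividing $[\ol P:L]$, the set $\{g^p:g\in\ol P\smallsetminus L\}$ is compact and does not contain $1$. Choose $L_1$ disjoint from these finitely many sets.

Let $Q_1$ and $H_1$ be the images of $B$ and $H$ in $\ol P/L_1$. Put $\Delta=Q_1/H_1$, with adjacency defined by $H_1FH_1$, and again denote the base vertex by $\omega$. The group $\Gamma_1=A(\Delta)\rtimes Q_1$ is a quotient of $\Gamma$. Reducing labels modulo $L_1$ gives a homomorphism
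\[
\varphi_1:\Gamma_1\to(\ol P/L_1)\wr\Sym(Y),
\]
which is injective on $Q_1$. Let $K$ be its kernel.

\begin{lem}
The subgroup $K$ of $\Gamma_1$ satisfies \ref{K1} and \ref{K2}.
\end{lem}

\begin{proof}
By transitivity it is enough to consider $\nu=\omega$. The group $A_\omega$ is generated by the elements $xvx^{-1}$ with $x\in H_1FH_1$, so $\varphi_1(A_\omega)$ is supported in $\cS$. If the cosets $xH_Q$ of two such generators differ, their images have disjoint supports. If the cosets agree, their images are congruent modulo the solvable normal subgroup $(L/L_1)^Y$. So $\varphi_1(A_\omega)$ is solvable-by-abelian, and \ref{K1} holds.

Let $\mu=b\omega$ and $\mu'=b'\omega$, with $b,b'\in Q_1$. Let $g\in K\lambda$ with $\lambda\in A_\omega$, and suppose that $gW_{\mu'}$ equals or crosses $W_\mu$. Then $b^{-1}gb'W_\omega$ equals or crosses $W_\omega$. Hence
\[
b^{-1}gb'=\lambda_1\beta\lambda_2h,\qquad\lambda_1,\lambda_2\in A_\omega,\quad h\in H_1,
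\]
where $\beta=1$ in the first case and $\beta\in H_1F$ in the second. By \eqref{eq:sparse}, there is $y\in Y$ such that $b'y$, $hy$ and $\beta hy$ all lie outside $\cS$. Apply $\varphi_1$ and compare the labels of the two sides at $y$. This gives $b^{-1}b'=\beta h$. So $\mu'=b\beta\omega$, which equals $\mu$ in the first case and is adjacent to $\mu$ in the second.
\end{proof}

Take $\ell$ and $m$ from Proposition \ref{prop:torsion}, and put $V=\Gamma_1/(K^{[m]})^\dagger$. This is a finitely generated virtually abelian group. Define $P_+$ to be the image of $\Gamma$ in $E\times V$, and let $\ol P_+$ be its closure in
\[
\big(\ol P\wr\Sym(Y)\big)\times\widehat V .
\]
Both coordinates map to $\varphi_1(\Gamma_1)=\Gamma_1/K$, and the two maps agree on $\ol P_+$. So the kernel of $P_+\to E$ embeds in $K/(K^{[m]})^\dagger$. By Lemma \ref{lem:tower},
\begin{equation}\label{eq:solv}
\text{the kernel of $P_+\to E$ is solvable.}
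\end{equation}
The group $B$ embeds in $P_+$ through the first coordinate.

\begin{lem}
The group $P_+$ is admissible.
\end{lem}

\begin{proof}
It is finitely generated and amenable, and $\ol P_+$ is virtually prosolvable. Suppose that $g\in\ol P_+$ has prime order. By Proposition \ref{prop:torsion}, its image in $\Gamma_1/K$ is conjugate to the image of some $\beta\in Q_1$. Since $Q_1\cap K=1$, the order of $\beta$ is $1$ or a prime. By \eqref{eq:L1}, $\beta$ lies in $L/L_1$, and so it acts trivially on $Y$. Hence $g$ acts trivially on $Y$.

The first coordinate of $g$ thus lies in the torsion-free group $\ol P^{\,Y}$, and is trivial. The second coordinate then lies in the profinite completion of $K/(K^{[m]})^\dagger$. It is trivial by Lemma \ref{lem:tower}, a contradiction.
\end{proof}

We need one more invariant. Let $\Gamma$ map to $\Z\wr\Sym(Y)$ with the same permutations as before. Give the elements of $B$ the label $0$ everywhere. Give $v$ the label $1$ on $\supp v$ and $0$ elsewhere. The relations of $\Gamma$ and of $\Gamma_1$ are respected. We call these labels \emph{winding numbers}. The subgroup $K$ maps into $\Z^Y$, so the homomorphism factors through $V$. Hence winding numbers are defined and continuous on $\ol P_+$, with values in $\widehat\Z$.

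\subsection*{The new stage}

Let $u_+$ and $t_+$ be the images of $v$ and $vt$ in $P_+$. Then $P_+=\langle B_0,t_+,u_+\rangle$. The subgroup $B_+=\langle B_0,t_+\rangle$ is the image of $\Theta$, and it maps onto $E$ by Lemma \ref{lem:E}.

Let $\Sigma\le\ol P_+$ be the closure of the image of
\[
\langle H,\ v,\ v_\nu\ (\nu\in\lk\omega)\rangle\le\Gamma .
\]
By inspection of the generators,
\begin{equation}\label{eq:sigma}
\begin{gathered}
\text{elements of $\Sigma$ commute with $u_+$ and preserve $\cS$;}\\
\text{outside $\cS$ they have labels in $\ol H$ and winding numbers $0$.}
\end{gathered}
\end{equation}
Put $H_+=B_+\cap\Sigma$, which is closed in $B_+$. Put $\Omega_+=P_+/(P_+\cap\Sigma)$, with base point $\omega_+$. The $B_+$-orbit of $\omega_+$ is $B_+/H_+$.

The point $\omega_+$ is fixed by $H$, by $v$, and by the $bvb^{-1}$ with $b\in F$. As $F$ is symmetric, $v$ also fixes $b\omega_+$ for $b\in F$. The presentation of $\Gamma$ therefore gives a homomorphism
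\begin{equation}\label{eq:newlamps}
\Gamma\to\Z[\Omega_+]\rtimes P_+,\qquad b\mapsto b\ \ (b\in B),\qquad v\mapsto\delta_{\omega_+}u_+ .
\end{equation}
It sends $vt$ to $\delta_{\omega_+}t_+$. On $\Theta$ it gives a homomorphism $\pi_+:\Theta\to\Z[B_+/H_+]\rtimes B_+$ of the form required in \ref{S2}.

\begin{lem}
$(P_+,H_+,t_+,u_+)$ is a stage.
\end{lem}

\begin{proof}
\ref{S1} Clearly $t_+\in H_+$, and $u_+$ centralizes $H_+$. By Lemma \ref{lem:E}(c), the normal closure of $\varphi(v)$ in $E$ contains $\varphi(B_0)$. By \eqref{eq:solv}, the image of $B_0$ in $P_+$ modulo the normal closure of $u_+$ is solvable. Being perfect, it is trivial.

\smallskip
\ref{S2} It remains to find a non-trivial element of $\pi_+(\Theta)$ in the base group. Write $f=\prod_{\nu\in J}v_\nu^{e_\nu}$ in $\Gamma$, so that $e_\omega\ne0$. Let $n$ be a positive common multiple of $k$ and $[\Gamma_1:K^{[m]}]$. Put $x=f^n$ and $x'=gxg^{-1}$, where $g\in\Theta$ moves some point of $\supp v$ outside $\cS$.

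The images of $x$ and $x'$ in $P_+$ lie in $\{1\}\times K^{[m]}/(K^{[m]})^\dagger$. So they commute and act trivially on $Y$. Let $\xi:\Gamma\to\Z[\Omega_+]$ be the first component of \eqref{eq:newlamps}. Then $\pi_+([x,x'])$ is the element
\[
(1-x')\xi(x)-(1-x)\xi(x')\in\Z[\Omega_+].
\]
For $\nu=bH\in J$, put $\nu_+=b\omega_+$. Since $J$ is a clique, $f$ fixes each $\nu_+$, and $\xi(x)=n\sum_{\nu\in J}e_\nu\delta_{\nu_+}$.

Let $O$ be the orbit of $\omega_+$ under $\langle x,x'\rangle$. The element $x$ acts trivially on $O$. The map $p\omega_+\mapsto p(\supp v)$ is well defined by \eqref{eq:sigma}. It is constant on $O$, and takes distinct values at the points $\nu_+$. So $\omega_+$ is the only one of these points in $O$. The restriction of $\pi_+([x,x'])$ to $O$ is therefore
\[
ne_\omega\,(\delta_{\omega_+}-\delta_{x'\omega_+}).
\]
Now $x'$ has winding number $ne_\omega\ne0$ at a point outside $\cS$. By \eqref{eq:sigma}, its image is not in $\Sigma$. Hence $x'\omega_+\ne\omega_+$, and $\pi_+([x,x'])$ is non-trivial.

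\smallskip
\ref{S3} Let $z\in\ol H_+$ centralize $B_+'$. Its first coordinate centralizes $E'$, which contains $(B')^Y\rtimes\Alt(Y)$. So $z$ acts trivially on $Y$, and has a constant label that centralizes $B'$. This label lies in $\ol H$ by \eqref{eq:sigma}, so it is trivial by \ref{S3} for the old stage.

The winding numbers of $z$ are invariant under $\Alt(Y)$ and vanish outside $\cS$. So they vanish everywhere. The sum of the winding numbers is a continuous homomorphism $\ol B_+\to\widehat\Z$ that sends $t_+$ to the non-zero integer $|\supp v|$. Since $\ol B_+/\ol{B_+'}$ is topologically generated by $t_+$, the kernel of this homomorphism is $\ol{B_+'}$. Thus $z$ is a central element of $\ol{B_+'}$.

The projection of $\ol{B_+'}$ to $\widehat V$ is topologically perfect, and has an open abelian subgroup, say of index $d$. The transfer to this subgroup is trivial, and it sends each central element to its $d$-th power. So the second coordinate of $z$ has finite order. Since $\ol P_+$ is torsion-free, $z=1$.

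\smallskip
\ref{S4} Let $D_+\subset P_+$ be finite, and let $D\subset P$ be the finite set of labels of its elements. Consider a product $g=h_1d_1h_2d_2h_3$ with $h_i\in\ol H_+$ and $d_i\in D_+$. By \eqref{eq:sparse}, there is $y\in Y$ such that $y$, $d_2h_3y$ and $d_1h_2d_2h_3y$ all lie outside $\cS$. By \eqref{eq:sigma},
\[
c(g,y)\in T:=\ol HD\ol HD\ol H .
\]
So it suffices to show, for each fixed $y$, that $\{g:c(g,y)\in T\}$ is null in every left coset of $\ol{B_+'}$.

The first projection maps $\ol{B_+'}$ onto $\ol{E'}$, and preserves Haar measure. By Lemma \ref{lem:E}(b), $\ol{E'}$ contains the copy of $\ol{B'}$ at $y$. Multiplying on the right by an element of this copy multiplies the label at $y$ on the right by the same element. By \ref{S4} for the old stage, the condition $c(g,y)\in T$ therefore defines a null subset of each left coset of this copy. Fubini's theorem completes the proof.
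\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Let $w\in\cF$. If $\pi(w)=1$, then $w$ maps trivially to $\Gamma$ by \eqref{eq:normalform}, and so $\pi_+(w)=1$. If $\pi(w)\ne1$, then $w$ acts non-trivially on $Y$ by \eqref{eq:visible}. This action factors through $\pi_+$, so $\pi_+(w)\neq1$. This proves (a).

Suppose that $w\in\Theta'$ and $\pi(w)\neq1$. Let $R$ be the normal closure of $\pi_+(w)$ in $\pi_+(\Theta')$. By Lemma \ref{lem:E}, both $R$ and $\pi_+(\Theta')$ map onto $E'$. The kernel of $\pi_+(\Theta)\to E$ is solvable, by \eqref{eq:solv} and because the base group is abelian. So $\pi_+(\Theta')/R$ is solvable. It is also perfect, and hence trivial. This proves (b).
\end{proof}

\section{Concluding remarks}

The countable simple groups of \cite{GKO} can be chosen orderable and elementary amenable. A group as in Theorem \ref{thm:simple} can have neither property. A non-trivial finitely generated amenable right orderable group maps onto $\Z$ \cite{Mo}, and a finitely generated simple elementary amenable group is finite \cite{Ch}. Since $\Z\wr\Z$ is admissible, our groups can be chosen to have exponential growth.

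By \eqref{eq:normalform} and \eqref{eq:visible}, the groups we construct are locally embeddable into finite groups. Being infinite and simple, they are therefore not finitely presented.

\begin{remark}
Without simplicity, finite generation is much easier to obtain. Let $F$ be free of finite rank and let $F/N$ be perfect. Then $F'/N'$ is finitely generated. To see this, write the generators of $F/N'$ as $y_im_i$, with $y_i\in F'/N'$ and $m_i$ in the abelian normal subgroup $N/N'$. The subgroup generated by the $y_i$ and the $[m_j,y_i]$ is normalized by each $m_j$. So it is normal with abelian quotient, and it equals $F'/N'$. In particular, the WM groups of \cite[Example 4.6]{GKO} that come from minimal subshifts are finitely generated when $F$ is taken of finite rank. They are not simple.
\end{remark}

Our proof uses the profinite hypothesis of Theorem \ref{thm:simple} in an essential way. Residual finiteness gives \eqref{eq:visible}, torsion-freeness of $\ol P$ gives \eqref{eq:L1}, and prosolvability of $L$ gives \ref{K1}. We have not been able to remove this hypothesis.

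\begin{question}
Does every countable torsion-free amenable group embed in a finitely generated, torsion-free, amenable, simple group?
\end{question}

\begin{question}
Is there an infinite, finitely presented, torsion-free, amenable, simple group?
\end{question}

\end{document}
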